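\documentclass[a4paper, leqno, 12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\title{\textsc{Arithmetic Hilbert-Samuel formulae to all orders for locally symmetric varieties}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\DeclareMathOperator{\adeg}{\widehat{deg}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Imag}{Im}
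\newcommand{\XX}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\oX}{\overline{X}}
\newcommand{\oZ}{\overline{Z}}
\newcommand{\nb}{\overline{\nabla}}

\begin{document}
\setcounter{tocdepth}{1}
\maketitle

\begin{abstract}
Let $X$ be the quotient of a bounded symmetric domain by a neat arithmetic group of any rational rank, or a hyperbolic curve of finite type. An integral model of a toroidal compactification of $X$ gives an arithmetic degree $\chi(k)$ to the determinant of the space of cusp forms of weight $k$, endowed with the Petersson metric. We compute $\chi(k)$ up to a polynomial in $k$ and an error $O(k^{-\infty})$. Each stratum of the Baily-Borel compactification contributes an explicit term, built from a root system and the Gamma function of a cone. As a consequence, $\chi(k)$ has a complete asymptotic expansion. This extends the arithmetic Hilbert-Samuel formula of Freixas i Montplet, and the explicit constant of his Riemann-Roch formula, from pointed curves to all dimensions.
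\end{abstract}

\tableofcontents

\section{Introduction}
Let $D$ be a bounded symmetric domain of dimension $n$ and $G=\Aut(D)^{0}$. Let $\Gamma\subset G$ be a neat arithmetic group or, if $n=1$, any torsion free lattice. We call $X=\Gamma\backslash D$ a \emph{locally symmetric variety}. Write $X^{*}$ for its Baily-Borel compactification and $\oX$ for a smooth projective toroidal compactification, with normal crossings boundary $\partial X$. The line bundle $L=K_{\oX}(\partial X)$ carries the invariant metric, which is singular along $\partial X$. The space of cusp forms $S_{k}=H^{0}(\oX,K_{\oX}\otimes L^{k-1})$ consists of the square integrable holomorphic sections of $L^{k}$ on $X$. The higher cohomology of $K_{\oX}\otimes L^{k-1}$ vanishes for $k\geq 2$.

Let $\XX$ be an integral scheme, projective and flat over $\Int$, with a divisor $\partial\subset\XX_{\QQ}$. Assume that every connected component of $(\XX(\CC),\partial(\CC))$ is a pair $(\oX,\partial X)$ as above. Let $\KK$ and $\LL$ be any invertible sheaves on $\XX$ extending $\omega_{\XX_{\QQ}}$ and $\omega_{\XX_{\QQ}}(\partial)$. We study the arithmetic Hilbert function
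\[
\chi(k)=\adeg\big(\det R\Gamma(\XX,\KK\otimes\LL^{k-1}),\|\cdot\|_{L^{2}}\big),\qquad k\geq 2.
\]

For a pointed stable curve, Freixas i Montplet \cite[Th. A]{Fr} expresses $\chi(k)$ as the sum of a polynomial, an explicit transcendental term, and an exponentially small term given by Selberg zeta values. He deduces that $\chi(k)=\frac{1}{2}(\overline{\LL}{}^{2})k^{2}+O(k\log k)$ \cite[Th. B]{Fr}. For non-compact $X$ of arbitrary dimension, the best general result that we know in the literature is due to Berman and Freixas i Montplet \cite{BF}. It gives the leading term of $\chi(k)$, with an error $o(k^{n+1})$.

We determine the transcendental term in every dimension and every rank. Each stratum $Z$ of $X^{*}$, including $Z=X$, is a quotient of a boundary component $F$ of $D$. Attached to $F$ are its set $\Psi$ of non-compact positive roots, its Weyl dimension polynomial $\varpi$, a weight $\Lambda=\Lambda_{F}(k)$ which is affine in $k$, and the Gamma function $\gamma_{F}$ of a cone (Section \ref{section:conventions}). Put $d_{F}(k)=\varpi(\Lambda)$ and
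\begin{equation}\label{eq:theta}
\begin{split}
\vartheta_{F}(k)&=\frac{1}{2}\sum_{\alpha\in\Psi}\ \sum_{\substack{0<j<\langle\Lambda,\alpha^{\vee}\rangle\\ j\in\langle\Lambda,\alpha^{\vee}\rangle+\Int}}\varpi(\Lambda-j\alpha)\log j,\\
\Theta_{F}(k)&=\vartheta_{F}(k)-\frac{1}{2}d_{F}(k)\log\gamma_{F}(k).
\end{split}
\end{equation}

\begin{theoremA}
There are real numbers $c_{Z}$, depending only on the complex variety $X$ and the stratum $Z\subset X^{*}$, with the following properties.\\
i. For $k\geq 2$ we have $\dim S_{k}=\sum_{Z}c_{Z}\,d_{F}(k)$.\\
ii. For every $(\XX,\KK,\LL)$ as above there is a polynomial $P\in\RR[k]$ such that
\[
\chi(k)=P(k)+\sum_{Z}c_{Z}\,\Theta_{F}(k)+O(k^{-M})\quad\text{for all }M.
\]
Here $Z$ runs over the strata attached to all the components of $\XX(\CC)$.
\end{theoremA}

The polynomial $d_{F}$ has degree $\dim F$. If the lattice $\Gamma$ is irreducible, its rational boundary components are determined up to conjugacy by their dimension. The sums of the $c_{Z}$ needed in \emph{ii} can then be read off from \emph{i}. Thus, modulo polynomials and $O(k^{-\infty})$, the arithmetic Hilbert function is an explicit linear function of the geometric one.

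\begin{theoremB}
There is a complete asymptotic expansion
\[
\chi(k)\sim\frac{(\overline{\LL}{}^{n+1})}{(n+1)!}\,k^{n+1}+Q(k)\log k+\sum_{j=-\infty}^{n}a_{j}k^{j},
\]
where $(\overline{\LL}{}^{n+1})$ is the arithmetic self-intersection number for the invariant metric \cite{BKK}, \cite{BF}. If we write $\sum_{\alpha\in\Psi}\varpi(\Lambda-j\alpha)=\sum_{r}p_{F,r}(k)j^{r}$, then
\[
Q(k)=-\frac{1}{2}\sum_{Z}c_{Z}\Big(\sum_{r}\zeta(-r)\,p_{F,r}(k)+d_{F}(k)\,q_{F}(k)\Big),
\]
with $q_{F}$ the affine function \eqref{eq:q}. This polynomial has degree at most $n$, so that the leading term approximates $\chi(k)$ up to $O(k^{n}\log k)$. The $a_{j}$ with $j<0$ are those of $\sum_{Z}c_{Z}\Theta_{F}$, and do not depend on the model.
\end{theoremB}

Theorem A falls short of an exact Riemann-Roch formula in two respects. We do not express the lower coefficients of the polynomial part by arithmetic characteristic classes, and we do not identify the remainder with a zeta value. On these two points \cite[Th. A]{Fr} is more precise for curves. We also leave aside groups with torsion and vector valued forms.

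The proof uses neither the Selberg trace formula nor a degeneration in moduli. A high finite difference of $\chi$ is the torsion of the Koszul complex of a system of modular forms, and this torsion is asymptotic to the trace of a Toeplitz operator. We classify the traces on a suitable algebra of symbols: there is exactly one for each stratum of $X^{*}$ (Theorem \ref{theorem:trace}). The contribution of a stratum is then transferred to the compact dual of $F$, where Jantzen's sum formula computes it.

Several earlier works are close to ours. For curves, the theory of \cite{Fr} was developed further by Freixas i Montplet-von Pippich \cite{FvP} and Finski \cite{Fi2}. For compact $X$, the existence of an expansion follows from Gillet-Soul\'e \cite{GS} and from Finski's refinement \cite{Fi1} of the theorem of Bismut-Vasserot. For compact hermitian symmetric spaces the expansion of the torsion is computed by K\"ohler \cite{Koe}, and the link with Jantzen's formula is due to Kaiser-K\"ohler \cite{KK}. Dimension formulae of the shape \emph{i} are known in many cases, with explicit coefficients; see Wakatsuki \cite{Wa} for Siegel modular forms. A Toeplitz calculus on non-compact manifolds, for symbols which are constant at infinity, is given in \cite{ILMM}. We also borrow three ideas: multiplication by sections as an approach to Hilbert-Samuel formulae \cite{AB}, the uniqueness of the trace of a star product on a connected symplectic manifold \cite{NT}, and the rescaling of the differentials of a double complex \cite{BGS}.

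Section \ref{section:conventions} fixes the notations. Section \ref{section:toeplitz} develops the Toeplitz calculus, and Section \ref{section:symbols} computes the traces. Theorems A and B are proved in Section \ref{section:koszul}. Section \ref{section:applications} makes them explicit for curves and Siegel modular varieties.

\section{Conventions and notations}\label{section:conventions}

\paragraph{Boundary components.} Our references are \cite[Ch. III]{AMRT} and \cite{Sa}. Let $F$ be a rational boundary component, possibly $F=D$. Let $P_{F}\subset G$ be its stabilizer, $W$ the unipotent radical of $P_{F}$, and $U$ the centre of $W$, seen as a vector space. There is a realization
\[
D=\{(z,w,t)\in U_{\CC}\times V\times F\mid Y:=\Imag z-\beta_{t}(w,w)\in\Omega\}.
\]
Here $\Omega\subset U$ is a symmetric cone, $V$ is a complex vector space, $\beta_{t}$ is real bilinear, and $F$ is in its Harish-Chandra realization. Write $\pi_{F}(z,w,t)=t$.

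The group $P_{F}$ is transitive on $D$, the map $Y$ is $P_{F}$-equivariant, and $W$ is simply transitive on the fibres of $(Y,t)$. The normal subgroup $J_{F}$ generated by $W$ and the linear part of the Levi factor has the fibres of $\pi_{F}$ as orbits. It contains the dilations $(z,w,t)\mapsto(uz,u^{1/2}w,t)$, $u>0$. An orbit of the hermitian part of the Levi factor gives a totally geodesic section of $\pi_{F}$.

The frame $e=dz\wedge dw\wedge dt$ of $L$ satisfies
\[
\|e\|^{2}=\delta(Y)\,h(t,\overline{t}).
\]
If $D$ is irreducible of genus $p$, then $\delta$ is a constant times the $p$-th power of the determinant of $\Omega$, and $h$ is the $p$-th power of the generic norm of $F$. In general one takes products over the irreducible factors. The polynomial $\delta$ transforms under $P_{F}$ by a character trivial on $\Gamma\cap P_{F}$. In particular $\log\delta$ has bounded gradient on $D$. The section $e_{F}=\delta^{-1/2}e$ is $J_{F}$-invariant. So the $J_{F}$-invariant sections of $L$ are the sections of a positive homogeneous line bundle $L_{F}$ on $F$, with holomorphic frame $e_{F}$ of square norm $h$.

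\paragraph{Constants.} Choose a compact Cartan subgroup of $\Aut(F)$ and a positive system whose set $\Psi$ of non-compact roots gives the holomorphic tangent space. Write $\rho=\rho_{c}+\rho_{n}$ for the half sum of positive roots, split into its compact and non-compact parts. Homogeneous line bundles $N_{\eta}$ on $F$ are indexed by the real weights $\eta$ orthogonal to the compact roots, with $K_{F}=N_{2\rho_{n}}$. The weight $\lambda_{F}$ of $L_{F}$ is integral: on each factor it is $p$ times the fundamental weight of the non-compact simple root. We put
\[
\varpi(\xi)=\prod_{\alpha>0}\frac{\langle\xi,\alpha^{\vee}\rangle}{\langle\rho,\alpha^{\vee}\rangle},\qquad
\Lambda_{F}(k)=\Big(k-\frac{1}{2}\Big)\lambda_{F}+\rho_{c},
\]
and, for a fixed $\theta_{0}$ in the dual cone $\Omega^{*}$,
\[
\gamma_{F}(k)=\int_{\Omega}\delta(Y)^{k-1}e^{-\langle\theta_{0},Y\rangle}dY.
\]
Thus $d_{F}=1$ and $\vartheta_{F}=0$ if $F$ is a point, and $\gamma_{F}=1$ if $F=D$. If $D$ is irreducible and $\Omega$ has rank $r$ and dimension $r+\mathsf{a}\,r(r-1)/2$, then up to a factor $c_{0}c_{1}^{k}$,
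\[
\gamma_{F}(k)=\prod_{i=0}^{r-1}\mathbf{\Gamma}\big(p(k-1)+1+i\mathsf{a}/2\big),
\]
where $\mathbf{\Gamma}$ is Euler's function \cite[Ch. VII]{FK}. By Stirling's formula, the coefficient of $\log k$ in the expansion of $\log\gamma_{F}(k)$ is, in all cases,
\begin{equation}\label{eq:q}
q_{F}(k)=(k-1)\deg\delta+\tfrac{1}{2}\dim\Omega.
\end{equation}

\paragraph{Compactifications.} Distances on projective varieties are induced by a Fubini-Study metric. We use the following facts.

(C1) \cite{BB}, \cite[Prop. 3.4]{Mu}. The normal variety $X^{*}$ has finitely many strata $Z=(\Gamma\cap P_{F})\backslash F$. Each is a point or a locally symmetric variety, and its inclusion extends to a morphism $\oZ\to X^{*}$ sending $\partial Z$ into strata of smaller dimension. The bundle $L$ descends to an ample line bundle on $X^{*}$. A point of $Z$ has a neighbourhood on which $e$ generates $L$ and $t$ stays in a compact subset of $F$. If $x\in D$ and $v\in\Gamma\cap\Omega$, then $x+\zeta v\to\pi_{F}(x)$ in $X^{*}$ as $\Imag\zeta\to\infty$.

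(C2) \cite{Bo}, \cite[Ch. 3 and 6]{Ko}. The variety $X$ is hyperbolically embedded in $X^{*}$. Equivalently, $X\to X^{*}$ is Lipschitz for the invariant metric of $X$.

(C3) \cite[Ch. III]{AMRT}, \cite[\S 3]{Mu}. The variety $\oX$ is covered by finitely many polydiscs, each relatively compact in a larger one, on which $\partial X=\{q_{1}\cdots q_{l}=0\}$. A polydisc is attached to a component $F_{0}$, whose frame $e$ generates $L$ on it, and to vectors $v_{i}\in\Gamma\cap\overline{\Omega}_{F_{0}}$. Translation by $\zeta v_{i}$ multiplies $q_{i}$ by $\exp(2\pi\sqrt{-1}\zeta)$ and fixes the other coordinates. For $I\neq\emptyset$, the vector $v_{I}=\sum_{i\in I}v_{i}$ lies in $\Omega_{F}$ for some rational $F$.

Put $y_{i}=-\log|q_{i}|$ and $H=1+\sum y_{i}$. Up to bounded factors this defines a function $H$ on $X$. We call the $\log q_{i}$, together with the remaining coordinates, \emph{logarithmic coordinates}. The invariant metric is at most a constant times the Poincar\'e metric of the punctured polydisc. By \cite{Mu}, it is at least $C^{-1}H^{-C}$ times the euclidean metric of the logarithmic coordinates. By Cauchy's inequalities, covariant derivatives and derivatives in these coordinates bound each other up to powers of $H$. A Lipschitz function on $X$ is $O(1+\log H)$, and all its powers are integrable.

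\paragraph{Miscellanea.} The sign $\sim$ means that sufficiently long truncations of the two sides agree up to $O(k^{-M})$, for every $M$. The sign $\equiv$ means the same after adding a polynomial in $k$. Constant factors in the metric or the volume form change $\chi$ by a polynomial. We put $\Delta_{a}\phi(k)=\phi(k)-\phi(k+a)$, and write $\av_{Z}$ for the mean value over $Z$ with respect to the invariant volume. A section is $C_{b}^{\infty}$ if it is bounded together with all its covariant derivatives.

\section{Toeplitz operators}\label{section:toeplitz}

\subsection{The product formula}
A \emph{symbol from weight $i$ to weight $j$} is a smooth section $f$ of $L^{j-i}$ on $X$. We write $f^{*}$ for its pointwise adjoint. It is \emph{moderate} if, for one exponent $A$, all its covariant derivatives are $O(H^{A})$. The Toeplitz operator $T_{f}:S_{k+i}\to S_{k+j}$ is multiplication by $f$ followed by the orthogonal projection $\Pi$.

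\begin{lemma}\label{lemma:mass}
For every $A\geq 0$ we have $\|H^{A}\varphi\|_{L^{2}}\leq C_{A}k^{A}\|\varphi\|_{L^{2}}$ for all $\varphi\in S_{k}$.
\end{lemma}
\begin{proof}
In a polydisc of (C3) write $\varphi=\phi\,e^{k}$, where $\phi$ is holomorphic and divisible by each $q_{i}$. The mass density is $|\phi|^{2}\|e\|^{2k-2}|e\wedge\overline{e}|$. The last factor is invariant under complex translations, and $\|e\|$ does not depend on $\arg q_{i}$. We have $|\partial_{y_{i}}\log\|e\||\leq C/y_{i}$, since $\log\delta$ has bounded gradient. The mean of $|\phi/q_{i}|^{2}$ over $\arg q_{i}$ is non-increasing in $y_{i}$. Let $\mu(y_{i})$ be the density integrated over all the other variables. It follows that $e^{y_{i}}\mu(y_{i})$ is non-increasing for $y_{i}\geq C'k$. Hence $\int y_{i}^{2A}\mu\leq C_{A}k^{2A}\int\mu$.
\end{proof}

\begin{proposition}\label{proposition:star}
There is a series $f\star g=\sum_{l\geq 0}k^{-l}C_{l}(f,g)$ such that $T_{f}T_{g}\sim T_{f\star g}$ in operator norm, for composable moderate symbols. Each $C_{l}$ is a sum of contractions of covariant derivatives of $f$ and $g$ with parallel tensors, and $C_{0}(f,g)=fg$. For functions, $C_{1}(f,g)-C_{1}(g,f)$ is a non-zero constant times the Poisson bracket $\{f,g\}$. If $g$ or $f^{*}$ is holomorphic, then $f\star g=fg$.
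\end{proposition}
\begin{proof}
Take the curvature of $L$ as K\"ahler form, and use it to identify $(0,1)$-forms with $(1,0)$-vectors. Let $j$ be the middle weight. The $\overline{\partial}$ operator of $\mathcal{W}_{l}=L^{k+j}\otimes TX^{\otimes l}$ becomes an operator $\nb:\mathcal{W}_{l}\to\mathcal{W}_{l+1}$. By the Bochner-Kodaira formula, the Dolbeault laplacian on $\mathcal{W}_{l}$-valued $(0,1)$-forms is $\nb^{*}\nb+k+R_{l}$. Here $R_{l}$ is a parallel self-adjoint endomorphism of $\mathcal{W}_{l+1}$, independent of $k$.

Define $A_{0}=0$ and $A_{l+1}=A_{l}\otimes 1+k+R_{l}$, so that $A_{l}=lk+O(1)$. For $l\geq 1$ and large $k$, the operator $\GG_{l}=(\nb^{*}\nb+A_{l})^{-1}$ on $L^{2}(\mathcal{W}_{l})$ has norm $O(1/k)$. Since $X$ is complete and $\overline{\partial}$ commutes with the laplacian, we have $\nb\GG_{l}=\GG_{l+1}\nb$. Hence, as forms on the domain of $\nb$,
\[
\Pi=1-\nb^{*}\GG_{1}\nb,\qquad\GG_{l}=A_{l}^{-1}-A_{l}^{-1}\nb^{*}\GG_{l+1}\nb.
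\]
Put $B_{l}=A_{l}^{-1}\cdots A_{1}^{-1}$ and $B_{0}=1$. For cusp forms $\varphi,\psi$, iteration gives
\begin{equation}\label{eq:product}
\begin{split}
\langle T_{f}T_{g}\varphi,\psi\rangle=&\sum_{l<M}(-1)^{l}\big\langle(\nb^{l}g)\varphi,\,B_{l}(\nb^{l}f^{*})\psi\big\rangle\\
&+(-1)^{M}\big\langle\GG_{M}(\nb^{M}g)\varphi,\,B_{M-1}(\nb^{M}f^{*})\psi\big\rangle.
\end{split}
\end{equation}
By Lemma \ref{lemma:mass}, all these sections are square integrable and the last term is $O(k^{2A-M})\|\varphi\|\|\psi\|$. The assertions follow by expanding the $B_{l}$ in powers of $1/k$.
\end{proof}

The same proof works for $C_{b}^{\infty}$ symbols on $D$ itself. It also works on $F$ for the square integrable holomorphic sections of $L_{F}^{k}\otimes N_{\eta}$, and the $C_{l}$ are then polynomial in $\eta$. On these domains $\|T_{f}\|\to 0$ forces $f=0$, as one sees by testing on reproducing kernels. Therefore the products $\star$ are associative.

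\subsection{Restriction to a boundary component}
Let $\mathcal{H}_{k}$ be the space of square integrable holomorphic sections of $L_{F}^{k-1/2}\otimes K_{F}^{1/2}$ on $F$, and $\star_{F}$ the corresponding product. This space is the holomorphic discrete series with parameter $\Lambda_{F}(k)$. Its Bergman function is the formal degree, which equals $d_{F}(k)$ for a suitable invariant volume. The product $\star_{F}$ is local and invariant, so it descends to $Z$. For a symbol $f$ on $Z$ from weight $j$ to itself, define
\[
\tr_{Z}f=d_{F}(k+j)\av_{Z}f.
\]

\begin{lemma}\label{lemma:cyclic}
Let $f$ go from weight $i$ to $j$, and $g$ from $j$ to $i$. Every coefficient of $d_{F}(k+j)f\star_{F}g-d_{F}(k+i)g\star_{F}f$ is the divergence of an invariant bidifferential expression in $f$ and $g$. Consequently $\tr_{Z}(f\star_{F}g)=\tr_{Z}(g\star_{F}f)$ whenever all the products $|\nabla^{a}f||\nabla^{b}g|$ are integrable on $Z$.
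\end{lemma}
\begin{proof}
Integrating by parts, write a coefficient as $f\cdot\mathcal{D}g$ plus such a divergence, with $\mathcal{D}$ a differential operator. Let $f,g$ have compact support in $F$. The map $\varphi\mapsto(\nb^{M}g)\varphi$ on $\mathcal{H}_{k+j}$ has Hilbert-Schmidt norm $O(k^{\dim F/2})$, and similarly for $f^{*}$. So \eqref{eq:product} gives an expansion in trace norm. The equality $\Tr T_{f}T_{g}=\Tr T_{g}T_{f}$ then yields $\int_{F}f\cdot\mathcal{D}g=0$, whence $\mathcal{D}=0$. The last assertion is Stokes' formula on the complete manifold $Z$.
\end{proof}

Let $f$ be a symbol on $F$ from weight $i$ to $j$, seen as a $J_{F}$-invariant symbol on $D$. For $\nu\in\CC$ put
\[
\res(\delta^{\nu}f)=\kappa_{ij}(\nu)f,\qquad
\kappa_{ij}(\nu)=\frac{\gamma_{F}(k+\frac{i+j}{2}+\nu)}{\sqrt{\gamma_{F}(k+i)\gamma_{F}(k+j)}}.
\]
By Stirling's formula, $\kappa_{ij}(\nu)$ expands as $(ck^{\deg\delta})^{\nu}$, with $c>0$, times a series $1+O(1/k)$ whose coefficients are polynomial in $\nu$. We define $\res(\delta^{\nu}(\log\delta)^{r}f)$ by differentiating in $\nu$, and extend $\res$ linearly.

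\begin{proposition}\label{proposition:res}
We have $\res(\sigma\star\sigma')=\res\sigma\star_{F}\res\sigma'$.
\end{proposition}
\begin{proof}
We may assume $F\neq D$. By the Paley-Wiener theorem \cite[Ch. XIII]{FK}, the square integrable holomorphic sections of $L^{k}$ on $D$ are the integrals
\[
\varphi=\Big(\int_{\Omega^{*}}e^{\sqrt{-1}\langle\theta,z\rangle/2}\phi_{\theta}(w,t)\,d\theta\Big)e^{k},
\]
with $\phi_{\theta}$ holomorphic. The group $W/\ker\theta$ is a Heisenberg group, the points $t\in F$ define polarizations of $W/U$, and $\phi_{\theta}(\cdot,t)$ lies in the corresponding Fock space. The bundle of Fock spaces twisted by half-forms is unitarily flat \cite{KW}. Let $h_{0}=\|dt\|^{2}$ be the invariant metric of $K_{F}$. By invariance of the volume form of $D$, the measure $|dw|^{2}$ is $h/h_{0}$ times a Haar measure of $W/U$. Flatness therefore identifies $\phi_{\theta}$ with a holomorphic function $\psi_{\theta}$ on $F$, with values in a fixed Hilbert space $\mathcal{F}$, so that
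\[
\int_{V}|\phi_{\theta}|^{2}e^{-\langle\theta,\beta_{t}(w,w)\rangle}|dw|^{2}=(h/h_{0})^{1/2}\|\psi_{\theta}(t)\|^{2}.
\]
Since $\Omega$ is homogeneous, $\int_{\Omega}\delta^{x-1}e^{-\langle\theta,Y\rangle}dY=\gamma_{F}(x)c_{0}(\theta)c_{1}(\theta)^{x}$ with $c_{0},c_{1}>0$. Up to a constant, Plancherel's formula gives
\[
\|\varphi\|^{2}=\int_{\Omega^{*}}\gamma_{F}(k)c_{0}(\theta)c_{1}(\theta)^{k}\int_{F}\|\psi_{\theta}\|^{2}\,h^{k-1/2}h_{0}^{1/2}\,\frac{|dt|^{2}}{h_{0}}\,d\theta.
\]
After rescaling, our Hilbert space is $L^{2}(\Omega^{*})\otimes\mathcal{F}\otimes\mathcal{H}_{k}$. Take $\nu$ imaginary and $f$ compactly supported. The same computation, applied to $\langle\delta^{\nu}f\varphi,\varphi'\rangle$, shows that
\[
T_{\delta^{\nu}f}=\kappa_{ij}(\nu)\;c_{1}^{\nu}\otimes 1\otimes T_{f}.
\]
By equivariance, $C_{l}(\delta^{\nu}f,\delta^{\nu'}f')$ is $\delta^{\nu+\nu'}$ times a symbol on $F$. Comparing the product formulae on $D$ and on $F$ proves the claim for these symbols. After division by $(ck^{\deg\delta})^{\nu+\nu'}$, each coefficient of the identity is polynomial in $\nu,\nu'$ and bidifferential in $f,f'$. So it holds for all $\nu,\nu',f,f'$, and it may be differentiated in $\nu,\nu'$.
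\end{proof}

\section{Degeneracy of symbols at the boundary}\label{section:symbols}
For a proper rational boundary component $F$, define the \emph{depth} of $x\in D$ by
\[
b_{F}(x)=\sup\{b>0\mid Y(x)-bv\in\Omega\text{ for some }v\in\Gamma\cap\Omega\}.
\]
If $x'$ is at distance at most $1$ from $x$, then $C^{-1}Y(x)\leq Y(x')\leq CY(x)$ for the order defined by $\Omega$, by equivariance. So $b_{F}$ is \emph{slowly varying}: it changes by a bounded factor on unit balls. It is multiplied by $u$ under the dilation of ratio $u$.

\begin{definition}
Let $\A$ be the class of $\Gamma$-invariant $C_{b}^{\infty}$ tensors $\sigma$ on $D$, with values in a power of $L$, with the following property. For every proper rational $F$ there is a $J_{F}$-invariant tensor $\sigma_{F}$ such that $\sigma-\sigma_{F}=O(b_{F}^{-M})$ for all $M$. We call $\sigma_{F}$ the \emph{boundary value} of $\sigma$, and put $\sigma_{D}=\sigma$.
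\end{definition}

The tensor $\sigma_{F}$ is the limit of the pull-backs of $\sigma$ by the dilations. It is therefore unique, $C_{b}^{\infty}$, and invariant under $\Gamma\cap P_{F}$. By interpolation on unit balls, all derivatives of $\sigma-\sigma_{F}$ are $O(b_{F}^{-\infty})$. So $\A$ is stable under products, contractions and covariant derivatives, and these commute with boundary values. The elements of a given type form a Fr\'echet space, with the best constants in these estimates as seminorms. A function in $\A$ extends to $X^{*}$ by its boundary values.

For large $a$, let $s=(s_{1},\ldots,s_{N})$ be sections of $L^{a}$ without common zero on $X^{*}$. Put
\[
m=\sum\|s_{i}\|^{2},\qquad\ell=\log m.
\]
Write $s=\phi\,e^{a}$. By (C1), $\phi(x+\zeta v)$ tends to $\phi_{F}(\pi_{F}x)$, where $\phi_{F}:F\to\CC^{N}\setminus 0$ is holomorphic. Put $s_{F}=\phi_{F}e^{a}$ and $s^{F}=\phi_{F}e_{F}^{a}$, so that $s_{F}=\delta^{a/2}s^{F}$.

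\begin{lemma}\label{lemma:forms}
For large $b_{F}$ we have $\|s-s_{F}\|\leq C\|s\|e^{-2\pi b_{F}}$. The tensors $s/\sqrt{m}$ and $d\ell$ lie in $\A$, and their boundary values are obtained by replacing $s$ with $s_{F}$. The distance in $X^{*}$ from $x$ to $\pi_{F}(x)$ is $O(e^{-2\pi b_{F}(x)})$.
\end{lemma}
\begin{proof}
On a neighbourhood as in (C1), $\ell=\log|\phi|^{2}+a\log\delta+a\log h$. The first term is smooth on $X^{*}$, hence has bounded gradient by (C2). The other two also have bounded gradient. Thus $\ell$ is Lipschitz on $D$. Cauchy's inequalities on unit balls then show that $s/\sqrt{m}$ and $d\ell$ are $C_{b}^{\infty}$.

Suppose $Y(x)-bv\in\Omega$. Put $g(q)=\phi(x+\zeta v)$, where $q=e^{2\pi\sqrt{-1}\zeta-2\pi b}$. This is a holomorphic map from the unit disc to $\CC^{N}\setminus 0$, with $g(0)=\phi_{F}(\pi_{F}x)$ and $g(e^{-2\pi b})=\phi(x)$. Notice that $t$ is constant along the disc. By the Schwarz lemma, $\log|g|$ and the projectivization $[g]$ are Lipschitz for the Poincar\'e metric of the punctured disc, uniformly in $x,v,b$.

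We now argue as in Noguchi's extension theorem \cite[Ch. 6]{Ko}. The length of $[g](|q|=r)$ and the area of $[g](|q|\leq r)$ are $O(1/|\log r|)$. By Lelong's lower bound for areas, the diameter of $[g](|q|\leq r)$ tends uniformly to $0$ with $r$. So for a uniform $r$ there is a unit linear form $\lambda$ with $|\lambda(g)|\geq|g|/2$ on $|q|\leq r$. The harmonic function $\log|\lambda(g)|$ has bounded oscillation on $|q|=r$, hence on the disc. Thus $|g|\asymp|g(0)|$ there, and $|g(q)-g(0)|\leq C|q||g(q)|$.

This proves the first estimate. As $s_{F}/\|s_{F}\|$ is $J_{F}$-invariant, $s/\sqrt{m}\in\A$. The identity $\nb(s/\sqrt{m})=-\frac{1}{2}\overline{\partial}\ell\cdot s/\sqrt{m}$ gives the claim on $d\ell$. For the last assertion, choose $s$ defining an embedding.
\end{proof}

It follows that the symbols $m^{\nu}\ell^{r}\sigma$, with $\nu\in\RR$ and $\sigma\in\A$, are moderate, and that their span is stable under the $C_{l}$. We define their boundary values by replacing $s$ with $s_{F}$ and $\sigma$ with $\sigma_{F}$. This is unambiguous, since it gives their expansion along dilation orbits. For a symbol of this kind we abbreviate $\res\sigma_{F}$ to $\res\sigma$, and we put
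\[
\tau_{Z}(\sigma)=\tr_{Z}(\res\sigma)\quad\text{for }\sigma\in\A+\ell\A.
\]
For a function $\sigma\in\A$ in weight $0$, this is just $d_{F}(k)\av_{Z}\sigma$. By Lemma \ref{lemma:cyclic} and Proposition \ref{proposition:res},
\begin{equation}\label{eq:cyclic}
\tau_{Z}(f\star g)=\tau_{Z}(g\star f)\qquad(f\in\A+\ell\A,\ g\in\A).
\end{equation}

\begin{theorem}\label{theorem:trace}
There are real numbers $c_{Z}$, independent of $s$, and real numbers $c_{Z}'$, such that for all functions $\sigma,\sigma'\in\A$,
\[
\Tr(T_{\sigma+\ell\sigma'}\mid S_{k})\sim\sum_{Z}\big(c_{Z}\,\tau_{Z}(\sigma+\ell\sigma')+c_{Z}'\,\tau_{Z}(\sigma')\big).
\]
\end{theorem}

The proof occupies the rest of this section.

\subsection{Extension of functions from a stratum}
Call a function on a projective variety \emph{log-flat} if its modulus of continuity is $O(|\log\epsilon|^{-M})$ for all $M$. If $\pi:E'\to E$ is a surjective morphism of projective varieties, then $f$ is log-flat if and only if $f\circ\pi$ is, with equivalent systems of seminorms. Indeed $\pi$ is Lipschitz. Conversely, by \L{}ojasiewicz's inequality, two points whose images are $\epsilon$-close lie within $C\epsilon^{c}$ of two points with the same image.

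In a polydisc of (C3), if $v_{I}\in\Omega_{F}$, then
\begin{equation}\label{eq:depth}
2\pi b_{F}\geq\min_{i\in I}y_{i}-C.
\end{equation}
On the other hand $b_{F}\leq CH$, by Lemma \ref{lemma:forms} and \L{}ojasiewicz's inequality. Hence $H\asymp 1+\sup_{F}b_{F}$, and $H$ is slowly varying.

\begin{lemma}\label{lemma:flat}
Every function $\sigma\in\A$ is log-flat on $X^{*}$, with constants bounded by seminorms of $\sigma$.
\end{lemma}
\begin{proof}
It is enough to work on $\oX$. Let $x,x'\in X$ be at distance $\epsilon$ in a polydisc, and let $I=\{i\mid|q_{i}(x)|<\sqrt{\epsilon}\}$. Let $x''$ have the coordinates $q_{i}(x)$ for $i\in I$, and otherwise those of $x'$. The invariant distance from $x$ to $x''$ is $O(\sqrt{\epsilon})$. This settles the case $I=\emptyset$.

Otherwise let $v_{I}\in\Omega_{F}$. The rays issued from $x$ and $x''$ in the direction $\sqrt{-1}v_{I}$ stay at distance $O(\sqrt{\epsilon})$. Those issued from $x''$ and $x'$ have the same limit in $\oX$. Hence $\sigma_{F}(x)-\sigma_{F}(x')=O(\sqrt{\epsilon})$. By \eqref{eq:depth}, $\sigma-\sigma_{F}=O(|\log\epsilon|^{-\infty})$ at $x$ and at $x'$. So $\sigma$ has a log-flat extension to $\oX$. Every point of $\partial X$ is the limit of such a ray, so this extension is given by the boundary values.
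\end{proof}

Everything above applies to a stratum $Z$ in place of $X$. Let $\Sch(Z)$ be the Fr\'echet space of functions on $Z$ all of whose covariant derivatives are $O(H^{-\infty})$, with $H$ now attached to $\oZ$. These are the Schwartz functions in logarithmic coordinates. By Lemma \ref{lemma:flat} and interpolation, they are also the $C_{b}^{\infty}$ functions whose extension by zero to $\oZ$ is log-flat.

\begin{lemma}\label{lemma:extension}
There is a continuous linear map $f\mapsto\widetilde{f}$ from $\Sch(Z)$ to $\A$ such that $\widetilde{f}|_{Z}=f$, and $\widetilde{f}=0$ on the other strata of dimension at most $\dim Z$.
\end{lemma}
\begin{proof}
Extend $f$ by zero to the union $E$ of the strata of dimension at most $\dim Z$. The surjection $\oZ\sqcup(E\setminus Z)\to E$ shows that the result is log-flat. Whitney's linear extension operator preserves concave moduli of continuity up to a constant \cite[VI.2.2]{St}. It provides a log-flat function $\Ext f$ on $X^{*}$. We make it smooth by a factorization in the manner of Dixmier-Malliavin \cite{DM}.

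For $l\geq 0$, let $\mathsf{K}_{l}$ be the $G$-invariant averaging operator on $D$ defined by a standard radial bump function of radius $2^{-l}$ and mass $1$. On $J_{F}$-invariant functions it induces an invariant averaging operator $\mathsf{K}_{l}^{F}$ on $F$, of radius $O(2^{-l})$. If $g$ is log-flat on $X^{*}$, then $g-g\circ\pi_{F}=O(b_{F}^{-\infty})$ for every $F$, by Lemma \ref{lemma:forms}. Hence $\mathsf{K}_{l}g\in\A$, with boundary values $\mathsf{K}_{l}^{F}g$. Each seminorm of $\mathsf{K}_{l}g$ is at most $2^{Cl}$ times a log-flat seminorm of $g$.

By elliptic estimates on unit balls of $F$, the topology of $\Sch(Z)$ is defined by the norms $\|f\|_{M,j}=\sum_{i\leq j}\sup H^{M}|(\nabla^{*}\nabla)^{i}f|$. Since $\mathsf{K}_{l}^{F}$ commutes with the laplacian,
\[
\|(1-\mathsf{K}_{l}^{F})f\|_{M,j}\leq C_{M}\min\big(\|f\|_{M,j},\,2^{-l}\|f\|_{M,j+1}\big).
\]
Put $f_{0}=f$ and $f_{l+1}=(1-\mathsf{K}_{l}^{F})f_{l}$. Use the second bound for the last $r$ factors and the first bound for the others. This gives $\|f_{l}\|_{M,j}\leq C_{r}C_{M}^{l}2^{-rl}\|f\|_{M,j+r}$ for every $r$. So $\widetilde{f}=\sum_{l}\mathsf{K}_{l}\Ext f_{l}$ converges in $\A$. Its value on $Z$ is $\sum_{l}(f_{l}-f_{l+1})=f$, and it vanishes on $E\setminus Z$.
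\end{proof}

\subsection{Poisson brackets and traces}
Let $\A_{0}$ be the space of functions $\sigma\in\A$ with $\av_{Z}\sigma=0$ for all $Z$.

\begin{proposition}\label{proposition:brackets}
i. There are real functions $\varepsilon_{Z}\in\A$ with mean $1$ on $Z$ and mean $0$ on every other stratum.\\
ii. Every $\sigma\in\A_{0}$ is a countable sum $\sum_{i}\{f_{i},g_{i}\}$ of brackets of functions in $\A$, with $\sum_{i}\mathsf{p}(f_{i})\mathsf{p}(g_{i})<\infty$ for every continuous seminorm $\mathsf{p}$.
\end{proposition}
\begin{proof}
\emph{i}. Extend a bump function of mean $1$ from each stratum. The matrix of their means is unitriangular.

\emph{ii}. By Proposition \ref{proposition:res}, the bracket restricts on $Z$ to the bracket for the curvature form $\omega$ of $L_{F}$. In particular brackets lie in $\A_{0}$.

Let $d=\dim Z>0$, and let $f\in\Sch(Z)$ have mean zero. We claim that $f\omega^{d}$ has a Schwartz primitive. By a partition of unity on $\oZ$ and the connectedness of $Z$, we may assume that $f$ is supported in one polydisc. In logarithmic coordinates we then work on a product of half-lines, circles and intervals. The usual construction of a primitive, one variable at a time, preserves rapid decay and the support condition.

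Write the primitive as $\alpha\wedge\omega^{d-1}$, with $\alpha$ a Schwartz $1$-form. Cut $\alpha$ by a partition of unity into boxes of fixed size in logarithmic coordinates. This gives $\alpha=\sum f_{i}\,dg_{i}$, where $g_{i}$ is a coordinate function, cut off outside a slightly larger box. The seminorms of $g_{i}$ and the number of boxes grow polynomially in $H$, while the seminorms of $f_{i}$ decay rapidly. Since $df_{i}\wedge dg_{i}\wedge\omega^{d-1}$ is a fixed multiple of $\{f_{i},g_{i}\}\omega^{d}$, the function $f$ is an absolutely summable series of brackets in $\Sch(Z)$.

Now let $\sigma\in\A_{0}$. It vanishes on the strata of dimension $0$. Suppose that it vanishes on those of dimension less than $d$, and let $\dim Z=d$. By Lemma \ref{lemma:flat} and (C1), $\sigma|_{Z}\in\Sch(Z)$. Write it as $\sum\{f_{i},g_{i}\}$ and subtract $\sum\{\widetilde{f}_{i},\widetilde{g}_{i}\}$ from $\sigma$. The result lies in $\A_{0}$, vanishes on $Z$, and is unchanged on the other strata of dimension at most $d$. After finitely many steps we reach $0$.
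\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:trace}]
Call \emph{asymptotic trace} a sequence of real linear forms $t_{k}$ on the real functions in $\A$, extended by complex linearity, with two properties. First, $|t_{k}|\leq k^{C}\mathsf{p}$ for some $C$ and some seminorm $\mathsf{p}$. Second, $t_{k+j}(f\star g)\sim t_{k+i}(g\star f)$ whenever $f\in\A$ goes from weight $i$ to $j$ and $g\in\A$ from $j$ to $i$.

\emph{Step 1}. An asymptotic trace is $O(k^{-\infty})$ on $\A_{0}$. Write $\sigma\in\A_{0}$ as in Proposition \ref{proposition:brackets}. Then
\[
\sum_{i}(f_{i}\star g_{i}-g_{i}\star f_{i})=c\,k^{-1}\sigma+\sum_{l\geq 2}k^{-l}\sigma_{l},\qquad c\neq 0,
\]
and $\sigma_{l}\in\A_{0}$ by \eqref{eq:cyclic}. By the Banach-Steinhaus theorem, the constants in the estimates for $t_{k}(f\star g-g\star f)$ are bounded by products of seminorms of $f$ and $g$. We may therefore sum over $i$, and $t_{k}$ of the right hand side is $\sim 0$. So if $t_{k}=O(k^{C})$ on each element of $\A_{0}$, the same holds with $C-1$. The claim follows by induction.

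\emph{Step 2}. An asymptotic trace is a constant linear combination of the $\tau_{Z}$, up to $O(k^{-\infty})$. By Step 1, $t_{k}\sim\sum_{Z}c_{Z}(k)\tau_{Z}$ with $c_{Z}(k)=t_{k}(\varepsilon_{Z})/d_{F}(k)$. If $g$ goes from weight $0$ to $1$ and $f$ from $1$ to $0$, then \eqref{eq:cyclic} gives
\[
\sum_{Z}\big(c_{Z}(k+1)-c_{Z}(k)\big)\tau_{Z}(f\star g)\sim 0.
\]
There are finitely many sections $g_{i}\in\A$ of $L$ with $\sum\|g_{i}\|^{2}=1$: apply Lemma \ref{lemma:forms} in the degrees $a+1$ and $a$, and multiply the normalized sections of the first system by the adjoints of those of the second. Take $f=\varepsilon_{Z'}g_{i}^{*}$ and $g=g_{i}$, and sum over $i$. We obtain a linear system in the unknowns $d_{F}(k)(c_{Z}(k+1)-c_{Z}(k))$, with matrix $1+O(1/k)$. Hence $c_{Z}(k+1)-c_{Z}(k)=O(k^{-\infty})$, and $c_{Z}(k)$ is a constant plus $O(k^{-\infty})$.

\emph{Step 3}. Since $\dim S_{k}=O(k^{n})$, Proposition \ref{proposition:star} shows that $\sigma\mapsto\Tr T_{\sigma}$ is an asymptotic trace. Step 2 defines the $c_{Z}$. The functional $\Phi(\sigma)=\Tr T_{\sigma}-\sum c_{Z}\tau_{Z}(\sigma)$ on $\A+\ell\A$ is then $\sim 0$ on $\A$. As $d\ell\in\A$, the coefficients of $(\ell f)\star g-\ell\,(f\star g)$ and of $g\star(\ell f)-\ell\,(g\star f)$ lie in $\A$. Therefore
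\[
\Phi(\ell\,(f\star g))\sim\Phi((\ell f)\star g)\sim\Phi(g\star(\ell f))\sim\Phi(\ell\,(g\star f)).
\]
So $\sigma'\mapsto\Phi(\ell\sigma')$ is an asymptotic trace, and Step 2 defines the $c_{Z}'$.
\end{proof}

\section{Torsion of Koszul complexes}\label{section:koszul}
The \emph{torsion} of an exact complex $(C^{\bullet},\dd)$ of finite dimensional hermitian spaces is $-\frac{1}{2}\sum_{j}(-1)^{j}j\log\det\square_{j}$, where $\square=\dd\dd^{*}+\dd^{*}\dd$. For an exact complex of lattices it equals $\sum_{j}(-1)^{j}\adeg C^{j}$.

Determinants of Toeplitz operators will be computed as follows. Let $\sigma_{u}$, $0\leq u\leq 1$, be a smooth path of self-adjoint matrices of formal symbols with $\sigma_{0}=1$. Assume that the coefficients of $\sigma_{u}$, of $\dot{\sigma}_{u}$ and of a $\star$-inverse $\sigma_{u}^{-1}$ are moderate with a common exponent, uniformly in $u$. By Proposition \ref{proposition:star}, long truncations of $T_{\sigma_{u}}$ are invertible for large $k$, with inverse asymptotic to $T_{\sigma_{u}^{-1}}$. Hence
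\begin{equation}\label{eq:logdet}
\log\det T_{\sigma_{1}}\sim\int_{0}^{1}\Tr T_{\sigma_{u}^{-1}\star\dot{\sigma}_{u}}\,du.
\end{equation}
Since the inverse has polynomially bounded norm, an error $O(k^{-\infty})$ in $T_{\sigma_{1}}$ does not affect this formula.

\subsection{Formal torsion on a stratum}
Fix a stratum $Z$. In this subsection and the next, products of symbols on $Z$ are $\star_{F}$-products. Call a matrix of formal symbols \emph{elliptic} if it has the form $k^{c}\mu\cdot(1+r)$. Here $c\in\RR$, $\mu$ is a positive function with $d\log\mu\in C_{b}^{\infty}$, the dot is the pointwise product, and $r$ is a series in $1/k$ with $C_{b}^{\infty}$ coefficients and no constant term. Such a symbol is invertible. Put
\[
\ld\sigma=\int_{0}^{1}\tr_{Z}(\sigma_{u}^{-1}\dot{\sigma}_{u})\,du,
\]
for a smooth path of elliptic symbols from $1$ to $\sigma$. The $1$-form under the integral is closed by Lemma \ref{lemma:cyclic}, and the data $(c,\log\mu,r)$ range over a vector space. So $\ld\sigma$ is independent of the path.

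An \emph{elliptic complex} is a pair of graded matrices of symbols $\dd,\dd^{*}$, of degrees $1,-1$ and of square zero, such that $\square=\dd\dd^{*}+\dd^{*}\dd$ is elliptic and $\dd,\dd^{*}$ are $(k^{c}\mu)^{1/2}$ times series with $C_{b}^{\infty}$ coefficients. We put
\[
\TT(\dd)=-\frac{1}{2}\sum_{j}(-1)^{j}j\ld\square_{j},
\]
and write $\str$ for the supertrace attached to $\tr_{Z}$.

\begin{lemma}\label{lemma:variation}
i. Shifting the degrees by $j$ multiplies $\TT(\dd)$ by $(-1)^{j}$.\\
ii. Let $\mathsf{B}$ be a diagonal matrix which depends only on $k$. If $\dd_{u}=e^{u\mathsf{B}}\dd e^{-u\mathsf{B}}$ and $\dd_{u}^{*}=e^{-u\mathsf{B}}\dd^{*}e^{u\mathsf{B}}$ form a path of elliptic complexes, then $\frac{d}{du}\TT(\dd_{u})=-\str\mathsf{B}$.
\end{lemma}
\begin{proof}
\emph{i}. The symbol $\dd+\dd^{*}$ conjugates the even part of $\square$ to the odd part. Conjugating a path and using Lemma \ref{lemma:cyclic}, we get $\sum(-1)^{j}\ld\square_{j}=0$. This implies the claim.

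\emph{ii}. Let $\mathsf{N}$ be the degree operator. Both differentials commute with $\square$, and $\str$ vanishes on supercommutators. From $[\mathsf{N},\dd]=\dd$ and $[\mathsf{N},\dd^{*}]=-\dd^{*}$ we obtain
\[
\str(\mathsf{N}\square^{-1}\dot{\square})=\str\big(\square^{-1}(\dd\dot{\dd}^{*}-\dd^{*}\dot{\dd})\big).
\]
As $\dot{\dd}=[\mathsf{B},\dd]$ and $\dot{\dd}^{*}=-[\mathsf{B},\dd^{*}]$, the right hand side is $2\str\mathsf{B}$.
\end{proof}

\subsection{Comparison with the compact dual}
\begin{construction}\label{construction}
Let $\check{F}$ be the compact dual of $F$. The bundle $L_{F}$ extends to a negative line bundle on $\check{F}$. For the metric invariant under the compact form, $\|e_{F}\|^{2}=h(t,-\overline{t})$. Choose an orthogonal basis $\xi_{i}(t)e_{F}^{-1}$, $1\leq i\leq N'$, of $H^{0}(\check{F},L_{F}^{-1})$, with the $\xi_{i}$ homogeneous polynomials, such that $\sum|\xi_{i}|^{2}=h(t,-\overline{t})$. Then
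\begin{equation}\label{eq:indefinite}
\sum(-1)^{\deg\xi_{i}}|\xi_{i}|^{2}=h(t,\overline{t}).
\end{equation}
On $F$, let $\dd'=\xi\wedge$ be the Koszul differential of $\bigoplus_{j}\bigwedge^{j}\CC^{N'}\otimes L_{F}^{-j}$. Let $\dd'^{*}$ be its adjoint for the \emph{indefinite} form with signs $(-1)^{\deg\xi_{i}}$ on $\CC^{N'}$. By \eqref{eq:indefinite}, the leading term of the laplacian $\square'$ is $1$.

Polarizing \eqref{eq:indefinite}, we see that the automorphisms of the hermitian line bundle $(F,L_{F})$ act linearly on $\CC^{N'}$, preserving the indefinite form and the section $\xi$. So $\CC^{N'}$ descends to a flat bundle on $Z$, and $\dd',\dd'^{*}$ descend as well. We multiply symbols entrywise in flat frames, and measure their size with an invariant positive metric on this homogeneous bundle. The invariant sections $\dd',\dd'^{*}$ are then $C_{b}^{\infty}$. The vector fields of Lemma \ref{lemma:cyclic} descend to $Z$ after taking matrix traces. Hence the previous subsection applies to these twisted symbols.
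\end{construction}

By the Euler-Maclaurin formula there is $\Xi_{r}\in\RR((1/x))+\RR[x]\log|x|$, unique up to a constant, with $\Xi_{r}(x+1)-\Xi_{r}(x)=x^{r}\log|x|$. It is the expansion of the sum of $j^{r}\log j$ over $0<j<x$, $j\in x+\Int$, up to a constant depending on $x$ modulo $1$. By uniqueness,
\begin{equation}\label{eq:reflection}
\Xi_{r}(1-x)=-(-1)^{r}\Xi_{r}(x)+\text{constant}.
\end{equation}
Write $x_{\alpha}=\langle\Lambda,\alpha^{\vee}\rangle$ and $\varpi(\Lambda-j\alpha)=\sum_{r}p_{\alpha,r}(\Lambda)j^{r}$. Since $\lambda_{F}$ is integral, $x_{\alpha}$ modulo $1$ does not depend on $k$. Hence
\begin{equation}\label{eq:formaltheta}
\vartheta_{F}\equiv\frac{1}{2}\sum_{\alpha\in\Psi}\sum_{r}p_{\alpha,r}(\Lambda)\,\Xi_{r}(x_{\alpha}).
\end{equation}

\begin{proposition}\label{proposition:dual}
We have $\TT(\dd')\equiv\Delta_{-1}^{N'}\vartheta_{F}$.
\end{proposition}
\begin{proof}
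We prove the statement for the product attached to any $L_{F}^{k}\otimes N_{\eta}$, with $\Lambda=k\lambda_{F}+\eta-\rho_{n}+\rho_{c}$, $d_{F}=\varpi(\Lambda)$, and $\vartheta_{F}$ given by \eqref{eq:formaltheta}. Our case is $\eta=\rho_{n}-\lambda_{F}/2$. The coefficients of both sides are polynomial in $\eta$, so we may assume that $\eta$ is integral.

Compute $\ld\square'_{j}$ along the straight path. By invariance, the function to be averaged over $Z$ is constant, and we evaluate it at $t=0$. Now substitute $-\overline{t}$ for $\overline{t}$. This carries the invariant metrics to those of $\check{F}$, and $\dd'^{*}$ to the adjoint of $\dd'$ for the definite form on $\CC^{N'}$. The terms of \eqref{eq:product} are tensorial under this substitution. They are also unchanged when $k$ and the K\"ahler form both change sign. So the substitution carries our product to the Toeplitz product on $\check{F}$ for the spaces
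\[
\check{S}_{k}=H^{0}(\check{F},L_{F}^{k}\otimes N_{\eta}),\qquad k\to-\infty,
\]
to which the proof of Proposition \ref{proposition:star} applies.

The dual of $\check{S}_{k}$ has highest weight $\mu=-k\lambda_{F}-\eta$. We have $\mu+\rho=-w_{c}\Lambda$, where $w_{c}$ is the longest element of the compact Weyl group. This element preserves $\Psi$, and $\varpi\circ(-w_{c})=\epsilon\varpi$ with $\epsilon=(-1)^{\dim F}$. By homogeneity, the trace of a Toeplitz operator on $\check{S}_{k}$ is the mean of its symbol times $\dim\check{S}_{k}=\epsilon\varpi(\Lambda)$. By \eqref{eq:logdet}, $\epsilon\TT(\dd')$ is thus the expansion, as $k\to-\infty$, of the torsion of the complex $\bigoplus_{j}\bigwedge^{j}\CC^{N'}\otimes\check{S}_{k-j}$.

On the Chevalley model of $\check{F}$ over $\Int$, the sheaf $L_{F}^{-1}$ is very ample. For $k\ll 0$ our complex therefore comes from an exact complex of lattices. Let $\check{\chi}(k)$ be the arithmetic degree of the lattice in $\check{S}_{k}$. The covolume of the lattice in $\CC^{N'}$ contributes a polynomial, so $\epsilon\TT(\dd')\equiv\Delta_{-1}^{N'}\check{\chi}$.

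The lattice in $\check{S}_{k}$ is dual to the Weyl module of highest weight $\mu$. Its highest weight vector is evaluation at the origin, which has square norm $\varpi(\mu+\rho)$ up to a factor $c_{0}c_{1}^{k}$. By Jantzen's formula \cite[II.8.17--8.19]{Ja}, the logarithm of the determinant of the normalized contravariant form on the Weyl module is
\[
-\sum_{\alpha>0}\ \sum_{0<j<\langle\mu+\rho,\alpha^{\vee}\rangle}\varpi(\mu+\rho-j\alpha)\log j.
\]
To obtain $2\check{\chi}$ modulo polynomials we add $\varpi(\mu+\rho)\log\varpi(\mu+\rho)$. This amounts to including the terms $j=\langle\mu+\rho,\alpha^{\vee}\rangle$. The compact roots contribute a polynomial. Replacing $\alpha$ by $w_{c}\alpha$, we find
\[
\epsilon\check{\chi}\equiv-\frac{1}{2}\sum_{\alpha\in\Psi}\sum_{j=1}^{-x_{\alpha}}\varpi(\Lambda+j\alpha)\log j
\equiv-\frac{1}{2}\sum_{\alpha,r}(-1)^{r}p_{\alpha,r}(\Lambda)\,\Xi_{r}(1-x_{\alpha}).
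\]
By \eqref{eq:reflection}, this is the formal series \eqref{eq:formaltheta} modulo polynomials.
\end{proof}

Let $\dd_{F}=s^{F}\wedge$ be the Koszul differential of $\bigoplus_{j}\bigwedge^{j}\CC^{N}\otimes L_{F}^{aj}$. With its usual adjoint, it is an elliptic complex on $Z$, by Lemma \ref{lemma:forms} and Proposition \ref{proposition:star}.

\begin{proposition}\label{proposition:stratum}
We have $\TT(\dd_{F})\equiv\Delta_{a}^{N}\vartheta_{F}$.
\end{proposition}
\begin{proof}
On the graded tensor product of the two Koszul complexes, consider $\dd_{x,y}=x\dd_{F}+y\dd'$ and $\dd_{x,y}^{*}=x\dd_{F}^{*}+y\dd'^{*}$. For $x,y\geq 0$ not both zero this is an elliptic complex, with $\mu=x^{2}\|s^{F}\|^{2}+y^{2}$.

Apply Lemma \ref{lemma:variation} \emph{ii} with $\mathsf{B}$ the degree operator of either factor. Then $\str\mathsf{B}$ is a finite difference of $d_{F}$ of order $N+N'-1$. It vanishes, since $N\geq n+1$ and $N'\geq 1$. So $\TT(\dd_{x,y})$ is constant for $x,y>0$.

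Compute $\ld$ along the path $\mu^{u}\cdot(1+ur)$. The coefficients of the integrand are $\log\mu$, and polynomials in $u$ and in the derivatives of $\dd_{x,y}/\sqrt{\mu}$, $\dd^{*}_{x,y}/\sqrt{\mu}$ and $d\log\mu$. On $x^{2}+y^{2}=1$, these polynomials are uniformly bounded and $|\log\mu|\leq|\log\|s^{F}\|^{2}|$, which is integrable. By dominated convergence, $\TT(\dd_{1,0})=\TT(\dd_{0,1})$.

By Lemma \ref{lemma:variation} \emph{i}, this equality reads $\Delta_{-1}^{N'}\TT(\dd_{F})=\Delta_{a}^{N}\TT(\dd')$. Proposition \ref{proposition:dual} gives $\Delta_{-1}^{N'}(\TT(\dd_{F})-\Delta_{a}^{N}\vartheta_{F})\equiv 0$. A formal expansion with a polynomial finite difference is a polynomial, and the claim follows.
\end{proof}

\subsection{Proof of the main theorems}
\begin{proof}[Proof of Theorem A]
Item \emph{i} is Theorem \ref{theorem:trace} for $\sigma=1$ and $\sigma'=0$, since both sides are polynomials for $k\geq 2$.

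For \emph{ii}, take any large $a$. By (C1), there are sections $s_{1},\ldots,s_{N}$ of $\LL^{a}$ on $\XX$ without common zero on $\XX_{\QQ}$. Tensor their Koszul complex with $\KK\otimes\LL^{k-1}$. Its cohomology sheaves are supported on finitely many closed fibres, and their Euler characteristics are polynomial in $k$ by Snapper's theorem. By additivity of the determinant of cohomology, $\Delta_{a}^{N}\chi$ is a polynomial plus the sum, over the components of $\XX(\CC)$, of the torsions of the exact complexes
\[
\Big(\bigoplus\nolimits_{j}\bigwedge\nolimits^{j}\CC^{N}\otimes S_{k+aj},\ T_{\dd}\Big),\qquad\dd=s\wedge.
\]

Fix a component. The laplacian of this complex is asymptotic to $T_{\sigma}$, where $\sigma=\dd\star\dd^{*}+\dd^{*}\star\dd=m(1+r)$. The series $r$ has coefficients in $\A$ and no constant term. For the path $\sigma_{u}=m^{u}(1+ur)$, the symbol $\int_{0}^{1}\sigma_{u}^{-1}\star\dot{\sigma}_{u}\,du$ is $\ell$ plus a series with coefficients in $\A$. Apply \eqref{eq:logdet} and Theorem \ref{theorem:trace} in each degree. The terms with $c_{Z}'$ are polynomial in $k$. By Proposition \ref{proposition:res}, $\res\dd$ and $\res\dd^{*}$ form an elliptic complex on $Z$, and $\res\sigma_{u}$ is an elliptic path from $1$ to its laplacian. So the torsion is $\equiv\sum_{Z}c_{Z}\TT(\res\dd)$.

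Since $s_{F}=\delta^{a/2}s^{F}$, the definition of $\kappa_{ij}$ gives $\res\dd=e^{\mathsf{B}}\dd_{F}e^{-\mathsf{B}}$ and $\res\dd^{*}=e^{-\mathsf{B}}\dd_{F}^{*}e^{\mathsf{B}}$, where $\mathsf{B}=\frac{1}{2}\log\gamma_{F}(k+aj)$ in degree $j$. By Stirling's formula, Lemma \ref{lemma:variation} \emph{ii} applies to this $\mathsf{B}$. Together with Proposition \ref{proposition:stratum}, it yields
\[
\TT(\res\dd)=\TT(\dd_{F})-\tfrac{1}{2}\Delta_{a}^{N}(d_{F}\log\gamma_{F})\equiv\Delta_{a}^{N}\Theta_{F}.
\]
Thus $R=\chi-\sum_{Z}c_{Z}\Theta_{F}$ satisfies $\Delta_{a}^{M}R=O(k^{-\infty})$ for large $M$. The same holds for $a+1$. The greatest common divisor of $(1-x^{a})^{M}$ and $(1-x^{a+1})^{M}$ is $(1-x)^{M}$, so $\Delta_{1}^{M}R=O(k^{-\infty})$. Summing tails $M$ times, we see that $R$ is a polynomial plus $O(k^{-\infty})$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Theorem A, \eqref{eq:formaltheta} and Stirling's formula, $\chi$ has an expansion in $\RR((1/k))+\RR[k]\log k$. The coefficient of $\log|x|$ in $\Xi_{r}(x)$ is the polynomial which equals $\sum_{j=1}^{x-1}j^{r}-\zeta(-r)$ at positive integers. The function $\varpi(\Lambda-j\alpha)$ changes sign under $j\mapsto x_{\alpha}-j$, so its sum over $0<j<x_{\alpha}$ vanishes when $x_{\alpha}$ is a positive integer. Hence the coefficient of $\log k$ in $\vartheta_{F}$ is $-\frac{1}{2}\sum_{r}\zeta(-r)p_{F,r}(k)$; being polynomial in $\Lambda$, this identity needs no integrality. With \eqref{eq:q} we obtain the formula for $Q$. As $\lambda_{F}$ is orthogonal to the compact roots, $\deg p_{F,r}\leq\dim F$. Since $q_{D}=0$, we get $\deg Q\leq n$.

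It remains to show that $\chi(k)=(\overline{\LL}{}^{n+1})k^{n+1}/(n+1)!+o(k^{n+1})$ along $k=aj+1$. Blow up the base ideal of $s$. This only modifies closed fibres, and changes $\chi$ by $O(k^{n})$. We may then write $\LL^{a}=\MM(E)$, with $\MM$ globally generated and $E$ a vertical effective Cartier divisor. The sheaf $\MM$ is generically big, and the invariant metric on it is semipositive and log-singular. For such a sheaf, the main theorem of \cite{BF} states that
\[
\adeg H^{0}(\XX,\KK\otimes\MM^{j})_{L^{2}}=\frac{(\overline{\MM}{}^{n+1})}{(n+1)!}j^{n+1}+o(j^{n+1}).
\]
The higher cohomology groups are finite. Their orders have logarithm $O(j^{n})$, by the Leray spectral sequence of the morphism defined by $\MM$. Finally, filter $\KK\otimes\LL^{aj}$ by the subsheaves $\KK\otimes\MM^{j-i}\otimes\LL^{ai}$. The quotients are line bundles on $E$. By Snapper's theorem they contribute $O(j^{n})$ plus $j^{n+1}/(n+1)!$ times
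\[
\sum_{r=0}^{n}\big(E\cdot\MM^{r}\cdot(\LL^{a})^{n-r}\big)=a^{n+1}(\overline{\LL}{}^{n+1})-(\overline{\MM}{}^{n+1}),
\]
where an intersection number above a prime $p$ is weighted by $\log p$. This gives the required leading term.
\end{proof}

\section{Application to curves and Siegel modular varieties}\label{section:applications}

\paragraph{Curves.} Let $X$ have genus $g$ and $\nu$ cusps. Then $d_{D}(k)=2k-1$, and $\gamma_{F}(k)=(2k-2)!$ at a cusp. The Riemann-Roch theorem gives $c_{X}=(2g-2+\nu)/2$, and the $c_{Z}$ of the cusps add up to $-\nu/2$. Therefore
\[
\sum_{Z}c_{Z}\Theta_{F}(k+1)=-\frac{2g-2+\nu}{2}\sum_{j=1}^{2k}\Big(j-k-\frac{1}{2}\Big)\log j+\frac{\nu}{4}\log(2k)!.
\]
Up to a polynomial this is $-\frac{1}{2}\log E_{k+1}(g,\nu)$, where $E_{k+1}$ is the constant in the Quillen metric of \cite{Fr}. So Theorem A agrees with \cite[Th. A]{Fr}, which is proved by an independent method, and Theorem B contains \cite[Th. B]{Fr}.

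\paragraph{Siegel modular varieties.} Let $\Gamma$ be the principal congruence subgroup of level $M\geq 3$ in $\mathrm{Sp}_{2g}(\Int)$. Then $S_{k}$ is the space of Siegel cusp forms of weight $\mathsf{w}=(g+1)k$. If $F$ is the Siegel space of degree $g-r$, we have
\[
\Lambda_{F}=\Big(\mathsf{w}-\frac{r}{2}-i\Big)_{1\leq i\leq g-r},\qquad
\gamma_{F}=\prod_{i=0}^{r-1}\mathbf{\Gamma}\Big(\mathsf{w}-g+\frac{i}{2}\Big),
\]
and $\Psi=\{e_{i}+e_{j}\mid i\leq j\}$ in the standard coordinates of the root system $C_{g-r}$. The dimension of $S_{k}$ is computed in \cite{Wa}, so that $\sum_{Z}c_{Z}\Theta_{F}$ is explicit for every $g$.

For $g=2$ and $\iota=\#\mathrm{Sp}_{4}(\Int/M)$, the dimension formula reads
\[
\dim S_{k}=\iota\left(\frac{1}{5760}\cdot\frac{(\mathsf{w}-1)(\mathsf{w}-2)(2\mathsf{w}-3)}{6}-\frac{\mathsf{w}-3/2}{288M^{2}}+\frac{1}{96M^{3}}\right).
\]
By Theorem B, each complex component contributes to the coefficient $Q$ of $\log k$ the polynomial
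\[
\begin{split}
&\frac{\iota}{5760}\left(\frac{(\mathsf{w}-1)(\mathsf{w}-2)^{2}}{4}-\frac{1}{40}\right)\\
&\qquad+\frac{\iota}{288M^{2}}\left(\frac{(2\mathsf{w}-3)(\mathsf{w}-3)}{4}+\frac{1}{12}\right)-\frac{\iota}{96M^{3}}\left(\mathsf{w}-\frac{9}{4}\right).
\end{split}
\]
The three terms come from the open threefold, the boundary modular curves and the boundary points, respectively.

\begin{thebibliography}{99}
\bibitem{AB} A. Abbes, T. Bouche, \emph{Th\'eor\`eme de Hilbert-Samuel ``arithm\'etique''}, Ann. Inst. Fourier 45 (1995).
\bibitem{AMRT} A. Ash, D. Mumford, M. Rapoport, Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem{BB} W. Baily, A. Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966).
\bibitem{BF} R. Berman, G. Freixas i Montplet, \emph{An arithmetic Hilbert-Samuel theorem for singular hermitian line bundles and cusp forms}, Compos. Math. 150 (2014).
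\bibitem{BGS} J.-M. Bismut, H. Gillet, C. Soul\'e, \emph{Analytic torsion and holomorphic determinant bundles I}, Comm. Math. Phys. 115 (1988).
\bibitem{Bo} A. Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972).
\bibitem{BKK} J. I. Burgos Gil, J. Kramer, U. K\"uhn, \emph{Arithmetic characteristic classes of automorphic vector bundles}, Doc. Math. 10 (2005).
\bibitem{DM} J. Dixmier, P. Malliavin, \emph{Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables}, Bull. Sci. Math. 102 (1978).
\bibitem{FK} J. Faraut, A. Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford Univ. Press, 1994.
\bibitem{Fi1} S. Finski, \emph{On the full asymptotics of analytic torsion}, J. Funct. Anal. 275 (2018).
\bibitem{Fi2} S. Finski, \emph{Analytic torsion for surfaces with cusps II}, arXiv:1812.11739.
\bibitem{Fr} G. Freixas i Montplet, \emph{Arithmetic Riemann-Roch and Hilbert-Samuel formulae for pointed stable curves}, arXiv preprint, March 2008.
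\bibitem{FvP} G. Freixas i Montplet, A.-M. von Pippich, \emph{Riemann-Roch isometries in the non-compact orbifold setting}, J. Eur. Math. Soc. 22 (2020).
\bibitem{GS} H. Gillet, C. Soul\'e, \emph{An arithmetic Riemann-Roch theorem}, Invent. Math. 110 (1992).
\bibitem{ILMM} L. Ioos, W. Lu, X. Ma, G. Marinescu, \emph{Berezin-Toeplitz quantization of non-compact manifolds}, arXiv:2605.19079.
\bibitem{Ja} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem{KK} C. Kaiser, K. K\"ohler, \emph{A fixed point formula of Lefschetz type in Arakelov geometry III}, Invent. Math. 147 (2002).
\bibitem{KW} W. Kirwin, S. Wu, \emph{Geometric quantization, parallel transport and the Fourier transform}, Comm. Math. Phys. 266 (2006).
\bibitem{Ko} S. Kobayashi, \emph{Hyperbolic complex spaces}, Springer, 1998.
\bibitem{Koe} K. K\"ohler, \emph{The full asymptotic expansion of analytic torsion on homogeneous spaces}, arXiv:2602.08132.
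\bibitem{Mu} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).
\bibitem{NT} R. Nest, B. Tsygan, \emph{Algebraic index theorem}, Comm. Math. Phys. 172 (1995).
\bibitem{Sa} I. Satake, \emph{Algebraic structures of symmetric domains}, Princeton Univ. Press, 1980.
\bibitem{St} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton Univ. Press, 1970.
\bibitem{Wa} S. Wakatsuki, \emph{The dimensions of spaces of Siegel cusp forms of general degree}, Adv. Math. 340 (2018).
\end{thebibliography}

\end{document}
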